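\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\GG{\mathcal G}
\def\HH{\mathcal H}
\def\II{\mathcal I}
\def\JJ{\mathcal J}
\def\OO{\mathcal O}
\def\PP{\mathcal P}
\def\VV{\mathcal V}
\def\sB{\mathsf B}
\def\sK{\mathsf K}
\def\sM{\mathsf M}
\def\sN{\mathsf N}
\def\RG{\mathrm{R}\Gamma}
\DeclareMathOperator{\Db}{D^b}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}

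\begin{document}
\title{Semistable Sheaves on Cubic Fourfolds and Stability Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li, Pertusi and Zhao proved that twisted cubics on a cubic fourfold without planes give Bridgeland stable objects in the Kuznetsov component. We extend this from twisted cubics to all semistable sheaves, on every smooth cubic fourfold. The projection of any twist of a stable Ulrich sheaf, of any dimension and degree, is Bridgeland stable; twisted cubics are a special case. The projection of an arbitrary Gieseker (semi)stable sheaf is Bridgeland (semi)stable after a twist depending only on its Hilbert polynomial. It follows that every Gieseker moduli space on the fourfold, and every Hilbert scheme of curves, is a closed subspace of a Bridgeland moduli space of the Kuznetsov component.
\end{abstract}

\maketitle

\section{Introduction}

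Curves on a smooth complex cubic fourfold $Y\subset\P^5$ are a classical source of hyperk\"ahler manifolds. The lines are parametrized by a hyperk\"ahler fourfold $F_Y$ \cite{BD}. When $Y$ contains no plane, the space $M_3$ of generalized twisted cubics maps onto a hyperk\"ahler eightfold $M_Y$ \cite{LLSvS}.

Both constructions are explained by the K3 category $\Ku(Y)$ of \cite{Kuz10}, which appears in the decompositions
\[\Db(Y)=\langle\Ku(Y),\OO_Y,\OO_Y(1),\OO_Y(2)\rangle=\langle\OO_Y(-1),\Ku(Y),\OO_Y,\OO_Y(1)\rangle.\]
Let $\pr\colon\Db(Y)\to\Ku(Y)$ be the projection given by the second decomposition, and let $\sigma$ be the stability condition on $\Ku(Y)$ constructed in \cite{BLMS}. Li, Pertusi and Zhao \cite{LPZ} showed that the objects $P_\ell=\pr(\II_\ell)$ of lines are $\sigma$-stable, with moduli space $F_Y$. Their main theorem concerns a cubic without planes. It says that $F'_C=\pr(\II_{C/\Sigma}(2))[-1]$ is $\sigma$-stable for every twisted cubic $C$, where $\Sigma$ is the cubic surface containing $C$, and that the moduli space of these objects is $M_Y$.

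The proofs in \cite{LPZ} are wall-crossing computations for two small Chern characters. The purpose of this paper is to show that the conclusion is not tied to small classes: Gieseker stability on $Y$ always turns into $\sigma$-stability. Throughout, (semi)stability of sheaves is in the sense of Gieseker and Simpson, with respect to $\OO_Y(1)$.

Recall that a coherent sheaf $U$ on $Y$ with support of dimension $m$, where $0\leq m\leq4$, is \emph{Ulrich} if its push-forward under a finite linear projection to $\P^m$ is a trivial bundle \cite{ES}. The support may be singular, reducible or non-reduced.

\begin{thm}\label{thm:ulrich}
Let $U$ be an Ulrich sheaf of any dimension on a smooth cubic fourfold $Y$, and let $n\in\Z$. Then $\pr(U(n))$ is $\sigma$-semistable, and it is $\sigma$-stable if and only if $U$ is stable. The functor $U\mapsto\pr(U(n))$ is fully faithful on Ulrich sheaves of a given dimension.
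\end{thm}

The objects $F'_C$ correspond to Ulrich sheaves of rank one on cubic surfaces and to points. So Theorem \ref{thm:ulrich} contains the stability statement of \cite{LPZ}, from which their description of $M_Y$ is deduced (see Section \ref{sec:cubics}).

For arbitrary sheaves a twist is necessary (Remark \ref{rmk:twist}), and our main result says that it is also sufficient. For a numerical class $u$ on $Y$, let $\overline M_H(u)$ be the projective moduli space of semistable sheaves. For a Mukai vector $v$, let $\overline M_\sigma(v)$ be the moduli space of $\sigma$-semistable objects. We drop the bar for the open subsets of stable objects. Let $K_j\in\Ku(Y)$, $j\in\Z$, be the objects given by the vertex of the cone over $Y$ (see Section \ref{sec:mf}).

\begin{thm}\label{thm:main}
For every polynomial $p$ there is an integer $n_0$ with the following properties. Let $Y$ be any smooth cubic fourfold, let $u$ be a numerical class on $Y$ with Hilbert polynomial $p$, let $n\geq n_0$, and let $v$ be the projection of $u(n)$.
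\begin{enumerate}
\item If $G$ is a semistable (resp.\ stable) sheaf of class $u$, then $\pr(G(n))$ is $\sigma$-semistable (resp.\ $\sigma$-stable).
\item The assignment $G\mapsto\pr(G(n))$ is a closed immersion $\overline M_H(u)\hookrightarrow\overline M_\sigma(v)$.
\item The numbers $b_j=\hom(K_j,\pr(G(n)))$ depend only on $p$ and $n$. The image of $M_H(u)$ is a union of connected components of the Brill--Noether locus
\[\{E\in M_\sigma(v):\hom(K_j,E)=b_j\text{ for all }j\}.\]
\end{enumerate}
\end{thm}

We do not make $n_0$ explicit, and we do not decide whether the locus in (3) has further components.

\medskip
\noindent\textbf{Applications.}
For every closed subscheme $C\subsetneq Y$ the object $\pr(\II_C(n))$ is $\sigma$-stable for large $n$. The whole Hilbert scheme of curves of any degree and genus embeds in a smooth symplectic variety $M_\sigma(v)$ (Corollary \ref{cor:hilb}). Moreover, the projection of a large twist preserves Harder--Narasimhan filtrations, so Gieseker stability on $Y$ can be read off from $\sigma$ (Corollary \ref{cor:HN}).

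\medskip
\noindent\textbf{Related works.}
Before \cite{LPZ}, twisted cubics on a very general cubic were treated in \cite{LLMS}, and points on a very general cubic containing a plane in \cite{Ouchi}. The class related to elliptic quintics and conics is studied in \cite{LPZ2}, and objects pushed forward from smooth hyperplane sections in \cite{FGLZ}. For Ulrich bundles on cubic threefolds see \cite{FP}. The only stability statement that we take from these papers is the one on $P_\ell$.

We work with matrix factorizations. The form of the central charge that we use, and the idea of comparing stability of factorizations with King's stability \cite{King}, go back to Walcher \cite{Walcher}. They underlie the Gepner type stability conditions of \cite{Toda,ALT}, but we do not need to know that $\sigma$ is of Gepner type. Theorem \ref{thm:main} is analogous to Yoshioka's theorem on Fourier--Mukai transforms of large twists on K3 and abelian surfaces \cite{Yoshioka}. It is also analogous to the embedding of Gieseker moduli spaces into moduli of Kronecker modules by \'Alvarez-C\'onsul and King \cite{ACK}. They use two twists which are far apart. Here only consecutive twists are available, and this is the main difficulty. We overcome it with methods of Green \cite{Green} and Macaulay.

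\medskip
\noindent\textbf{Plan of the paper.}
Section \ref{sec:ku} attaches to each object of $\Ku(Y)$ a module over an exterior algebra, its Betti module. In Section \ref{sec:criterion} we show that an object is $\sigma$-(semi)stable if its Betti module is. This condition is checked for Ulrich sheaves in Section \ref{sec:ulrich}, and for large twists of semistable sheaves in Section \ref{sec:large}, which ends with the proof of Theorem \ref{thm:main}. Section \ref{sec:appl} contains the applications.

\section{Kuznetsov component and matrix factorizations}\label{sec:ku}

We first collect the known properties of $\sigma$. Then we describe $\Ku(Y)$ by matrix factorizations, and we compute the objects attached to regular sheaves.

\subsection{The stability condition}\label{sec:sigma}

The Serre functor of $\Ku(Y)$ is $[2]$, and the Mukai pairing is $-\chi$. The left adjoint of the inclusion $\Ku(Y)\subset\Db(Y)$ sends $\OO_\ell(1)$ and $\OO_\ell(2)$ to classes $\lambda_1,\lambda_2$ spanning a lattice $A_2$ \cite{AT}. A line $\ell$ gives two objects of $\Ku(Y)$ \cite{KM}: the kernel $F_\ell$ of $\OO_Y^{\oplus4}\twoheadrightarrow\II_\ell(1)$, of class $\lambda_1$, and the extension
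\[\OO_Y(-1)[1]\to P_\ell\to\II_\ell,\]
of class $\lambda_1+\lambda_2$. Let $E\in\Ku(Y)$ have rank $r$ and determinant $\OO_Y(c)$. Since $\det N_{\ell/Y}=\OO_\ell(1)$, adjunction gives
\begin{equation}\label{eq:chi}
\RHom(F_\ell,E)=\RG(E|_\ell)[-1],\qquad \chi(F_\ell,E)=-(c+r),\qquad\chi(P_\ell,E)=-(2c+r),
\end{equation}
where the restriction is derived. We use the following results.

\begin{enumerate}
\item[(S1)] The central charge of $\sigma$ is the pairing with a vector of $A_2\otimes\C$ \cite[Proposition 9.10]{BLMS}. Its values on $\lambda_1$ and $\lambda_1+\lambda_2$ form a positively oriented real basis of $\C$, as one reads from the Chern characters in \cite[Sections 2.3 and 4]{LPZ}.
\item[(S2)] The stack of $\sigma$-semistable objects of given class $v$ and given phase has a proper good moduli space $\overline M_\sigma(v)$ \cite[Theorem 21.24]{BLMNPS}.
\item[(S3)] Every $P_\ell$ is $\sigma$-stable and $M_\sigma(\lambda_1+\lambda_2)\cong F_Y$ \cite[Theorem 1.1]{LPZ}. The Mukai homomorphism $(\lambda_1+\lambda_2)^\perp\to H^2(F_Y,\Z)$ is an isomorphism \cite[Theorem 29.2]{BLMNPS}.
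\end{enumerate}

\subsection{Betti modules}\label{sec:mf}

Let $V=H^0(\P^5,\OO(1))$ and $S=\Sym V$. Let $f$ be the equation of $Y$ and $R=S/(f)$. We write $R_X$ for the homogeneous coordinate ring of a subscheme $X\subset Y$. Put
\[\Phi(G)=\pr(G(1))[-2],\qquad\RG_{\geq0}(G)=\bigoplus_{k\geq0}\RG(Y,G(k)).\]
The functor $\Phi$ identifies $\Ku(Y)$ with the quotient of $\Db(Y)$ by $\langle\OO_Y(-2),\OO_Y(-1),\OO_Y\rangle$. By Orlov's theorem \cite{Orlov}, $\RG_{\geq0}$ identifies the same quotient with the bounded derived category of finitely generated graded $R$-modules modulo perfect complexes, and the latter is the homotopy category of graded matrix factorizations of $f$. We identify all these categories. Thus $\Phi(G)=\RG_{\geq0}(G)$.

It is convenient to give the elements of $V$ \emph{weight} $-2$. A graded matrix factorization is then a finite-dimensional graded vector space $\sB=\bigoplus\sB_j$, with an $S$-linear endomorphism $D$ of $\sB\otimes S$ of weight $-3$ such that $D^2=f$. So
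\[D=\sum_{k\geq0}D_k,\qquad D_k\colon\sB_j\to\sB_{j+2k-3}\otimes S_k.\]
The shift $[1]$ raises weights by $3$, and the twist $(1)$ of modules raises them by $2$. We denote by $\langle j\rangle$ the autoequivalence raising weights by $j$.

Every object $E$ has a minimal representative, with $D_0=0$. Then $D_1^2=0$, so $D_1$ makes $\sB$ a graded module over $\Lambda V^\vee$, with $V^\vee$ lowering weights by one. We call it the \emph{Betti module} $\sB(E)$. The constant term of a morphism of minimal factorizations commutes with $D_1$, so $\sB$ is a functor to graded modules. All submodules below are graded.

Let $K_j=\C\langle j-3\rangle$, where $\C$ is the residue field of $R$. Then $K_{j+3}=K_j[1]$, and
\begin{equation}\label{eq:betti}
\sB_j(E)=\Hom(E,K_{j+3})^\vee=\Hom(K_{j-3},E).
\end{equation}
The first equality is the usual computation of Betti numbers by means of the residue field, and the second is Serre duality. We will also use that
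\begin{equation}\label{eq:mod3}
E=0\quad\text{if the weights of $\sB(E)$ are all congruent modulo $3$.}
\end{equation}
Indeed, in this case all entries of $D$ have degree at least $3$, while $D^2=f$.

Let $\sM$ be a graded $R$-module whose minimal resolution over $S$ is linear, with terms $\sB_j\otimes S(-j)$ and differential $D_1$. A completion of $D_1$ to a matrix factorization $D_1+D_2+\cdots$ is the same as a system of higher homotopies for $f$. Such a system exists, and any of them yields a factorization representing $\sM$ \cite[Section 7]{Eis80}. Hence $\sB(\sM)=\mathrm{Tor}^S(\sM,\C)$. For example, the Betti modules of $R_\ell$, of $R_y$ for a point $y$, and of $\C$ are the exterior algebras on $4$, $5$ and $6$ generators.

Put $L_j(\ell)=R_\ell\langle j-2\rangle$. From the definitions, $L_2(\ell)=\Phi(\OO_\ell)=F_\ell$ and $L_3(\ell)=\Phi(\OO_\ell(-1))[1]=P_\ell$. A general line lies in a plane section of $Y$ which is a triangle $\ell\cup\ell'\cup\ell''$. The coordinate ring of the triangle is perfect, so $L_1(\ell)=R_\ell(-2)[1]\cong R_{\ell'\cup\ell''}$. For $y\in\ell$ we obtain distinguished triangles
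\begin{equation}\label{eq:triangles}
L_1(\ell)\to F_{\ell'}\to P_{\ell''},\qquad L_2(\ell)\to R_y\to L_3(\ell),\qquad R_y\to\C\to R_y\langle1\rangle.
\end{equation}
In particular the classes of the $K_j$ lie in $A_2$.

Set $\zeta=e^{i\pi/3}$ and $\eta=1+\zeta=\sqrt3\,e^{i\pi/6}$. For a graded vector space $\sB$ and $\phi\in\R$ define
\[Z(\sB)=\sum_j\zeta^j\dim\sB_j,\qquad\theta_\phi(\sB)=\Im\big(e^{-i\pi\phi}Z(\sB)\big)=\sum_j\sin\pi\big(\tfrac j3-\phi\big)\dim\sB_j.\]
By \eqref{eq:betti} the function $Z(E)=Z(\sB(E))$ is the pairing with a vector of $A_2\otimes\C$. It satisfies $Z(L_j(\ell))=9\zeta^j$. By (S1) we may act on $\sigma$ by $\widetilde{\mathrm{GL}}_2^+(\R)$, which does not change the (semi)stable objects, and assume that \emph{the central charge of $\sigma$ is $Z$ and the objects $P_\ell$ have phase $1$}. We denote the slicing by $\PP$. By \eqref{eq:chi},
\begin{equation}\label{eq:Z}
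Z(E)=3\eta\zeta^2r-9c\in3\eta\,\Z[\zeta].
\end{equation}
So nonzero objects of $\PP(0,1)$ have positive rank, and their phases are ordered by $c/r$.

\subsection{Regular sheaves and objects}

We call a sheaf \emph{regular} if it is $0$-regular in the sense of Castelnuovo and Mumford. For a regular sheaf $G$ on a projective space, the module $\RG_{\geq0}(G)$ has a linear resolution. Its Tor module is
\[\sB(G)=\bigoplus_jH^0(G\otimes\Omega^j(j)),\]
where $\Omega$ is the cotangent bundle of the projective space and the action is by contraction on $\Omega^j(j)\subset\Lambda^jV\otimes\OO$ (see \cite[Chapters 4 and 7]{Eis05}). So $\sB(\Phi(G))=\sB(G)$ for a regular sheaf on $Y$. This module has weights in $[0,5]$, and it does not involve $f$.

\begin{lem}\label{lem:ff}
On regular sheaves, $\Phi$ is fully faithful and injective on $\Ext^1$.
\end{lem}
\begin{proof}
Let $F$ and $G$ be regular. Let $T\to G$ be the restriction to $Y$ of the first three terms $\sB_k(G)\otimes\OO(-k)$, $k=0,1,2$, of the linear resolution. For these $k$, the complex $\RG(T(k))$ is the part of degree $k$ of the resolution. Hence the cone $G'$ of $T\to G$ is right orthogonal to $\OO_Y(-2),\OO_Y(-1),\OO_Y$, and $\RHom(\Phi(F),\Phi(G))=\RHom(F,G')$. It remains to see that $\Hom(F,T[j])=0$ for $j\leq1$. This holds because
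\[\Ext^{j+k}(F,\OO_Y(-k))=H^{4-j-k}(F(k-3))^\vee\]
vanishes for $j\leq1$ and $k\leq2$, by the regularity of $F$.
\end{proof}

Now let $G$ be a regular sheaf of dimension at most $4$ on $\P^5$. Choose a general flag $\P^5=\Pi_0\supset\Pi_1\supset\dots\supset\Pi_5$ of linear subspaces. Let $V_i=H^0(\Pi_i,\OO(1))$, and let $\sB^{(i)}$ be the $\Lambda V_i^\vee$-module $\sB(G(1)|_{\Pi_i})$, computed on $\Pi_i$. Its \emph{top part}, of weight $5-i$, is $H^0(G|_{\Pi_i})$.

\begin{lem}\label{lem:flag}
There are exact sequences of $\Lambda V_{i+1}^\vee$-modules
\[0\to\Lambda V_{i+1}\otimes H^0(G|_{\Pi_i})\to\sB^{(i)}\to\sB^{(i+1)}\to0.\]
In particular
\begin{equation}\label{eq:ZG}
Z(\sB(G(1)))=\sum_{i=0}^4\eta^{5-i}\,h^0(G|_{\Pi_i}).
\end{equation}
Let $\sN\subset\sB^{(0)}$ be a submodule with top part $W\subset H^0(G)$. Then $VW\subset\sN_0$, and the top part of the image of $\sN$ in $\sB^{(i)}$ contains the restriction $W|_{\Pi_i}$.
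\end{lem}
\begin{proof}
It is enough to treat one step. Let $x$ be the equation of $\Pi_1$ and let $\partial$ be the Koszul differential. We have the exact sequence
\[0\to\Lambda^jV_1\otimes\OO(-1)\to\Omega^j_{\P^5}(j)\to\Omega^j_{\Pi_1}(j)\to0,\]
whose first map is $\alpha\mapsto\partial(x\wedge\alpha)$. Both maps commute with contraction by $V_1^\vee=x^\perp$. The sequence stays exact after tensoring by $G(1)$, as $x$ is general, and after taking sections, as $H^1(G)=0$.

Contractions by five vectors give the maps $\Omega^5(5)=\OO(-1)\to\OO$ of multiplication by linear forms, so $VW\subset\sN_0$. Contraction by a vector $\xi$ with $\xi(x)=1$, followed by restriction of forms, gives up to sign the restriction map $\OO(-1)\to\OO_{\Pi_1}(-1)=\Omega^4_{\Pi_1}(4)$. This proves the last claim.
\end{proof}

\section{A criterion for stability}\label{sec:criterion}

In this section we reduce $\sigma$-stability to linear algebra. The key point is that the objects $K_j$ are $\sigma$-semistable. We deduce it from the stability of $P_\ell$, by going through the triangles \eqref{eq:triangles}.

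\subsection{Lines}

\begin{prop}\label{prop:lines}
For a general line $\ell$ and all $j$, the object $L_j(\ell)$ is $\sigma$-stable of phase $j/3$.
\end{prop}
\begin{proof}
For $j=3$ this is (S3), so it remains to treat $j=2$ and $j=1$. For $E\in\Ku(Y)$ let $\VV(E)$ be the perfect complex on $F_Y$ with fibers $\RHom(E,P_t)$, $t\in F_Y$. It has the following two properties.

(a) If $E\in\PP[k,k+1]$, then outside a finite set $\VV(E)$ is locally a complex of vector bundles in degrees $k$ and $k+1$. Indeed, by Serre duality and comparison of phases, a fiber can have cohomology in another degree only if a shift of $P_t$ is a stable factor of $E$. We tacitly remove these finite sets from $F_Y$.

(b) The rank of $\VV(E)$ is $-(2c+r)$. If it is zero, then $c_1(\VV(E))$ is up to sign the image of the class of $E$ under the Mukai homomorphism. So by (S3), if $Z(E)\neq0$, the complex $\VV(E)$ is not supported in codimension two.

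By \eqref{eq:chi}, the fiber of $\VV(F_\ell)$ at $t$ is $\RG(\II_t|_\ell)[-1]$. It is $\C[-1]$ if $t$ is disjoint from $\ell$, and $\C\oplus\C^2[-1]$ if $t$ meets $\ell$ in one point. We remove the point $\ell$ from $F_Y$. The lines meeting $\ell$ form a surface. Hence $\VV(F_\ell)=\JJ[-1]$, where $\JJ$ has rank one and projective dimension one, and is locally free outside codimension two. Thus $\JJ$ is torsion free and not locally free.

\emph{We have $F_\ell\in\PP(0,1)$.} Suppose that $F_\ell$ has a factor of phase $\leq0$. Then there is a triangle $A\to F_\ell\to B$ with $0\neq B\in\PP(k-1,k]$ and $A\in\PP(>k)$, for some integer $k\leq0$. By (a), $\VV(B)$ lives in degrees $\leq k$ and $\VV(A)$ in degrees $\geq k$. The long exact sequence gives $\VV(B)=0$, contradicting (b).

Suppose that $F_\ell$ has a factor of phase $\geq1$. Then there is a triangle $A\to F_\ell\to B$ with $0\neq A\in\PP[k,k+1)$ and $B\in\PP(<k)$, for some integer $k\geq1$. Now $\VV(B)$ lives in degrees $\leq k$. Hence $\HH^{k+1}\VV(A)=0$, and $\VV(A)[k]$ is a locally free quotient of $\HH^k\VV(F_\ell)$, nonzero by (b). So $k=1$ and $\JJ$ is a line bundle, which is false.

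\emph{The object $F_\ell$ is stable.} It has $(r,c)=(3,-1)$. If it is not stable, there is an exact sequence $0\to A\to F_\ell\to B\to0$ in $\PP(0,1]$ where $B$ has rank $1$ or $2$ and $c/r\leq-1/3$. We get $\HH^0\VV(B)=0$ and an exact sequence
\[0\to\HH^0\VV(A)\to\HH^1\VV(B)\to\JJ.\]
So $\HH^1\VV(B)$ is torsion free of rank $2c+r$, and it is nonzero by (b). Thus $-1/2<c/r\leq-1/3$, which is impossible for $r\leq2$.

\emph{The object $L_1(\ell)$ is stable.} The argument so far applies to every line. The map $F_{\ell'}\to P_{\ell''}$ in \eqref{eq:triangles} is nonzero, because $\sB(L_1(\ell))$ is indecomposable. It is therefore surjective in $\PP(0,1]$, and $L_1(\ell)$ is a subobject of $F_{\ell'}$ with $(r,c)=(3,-2)$. A destabilizing subobject $A\subset L_1(\ell)$ has rank $1$ or $2$ and $-2/3\leq c/r<-1/3$. So $(r,c)=(2,-1)$, and $\VV(A)$ has rank zero. By Serre duality and the autoequivalence $\langle-1\rangle$,
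\[\Ext^1(L_1(\ell),P_t)^\vee=\Hom(L_3(t),L_4(\ell))=\Hom(F_t,P_\ell),\]
which vanishes if $t$ is disjoint from $\ell$. As $\HH^1\VV(A)$ is a quotient of $\HH^1\VV(L_1(\ell))$, the complex $\VV(A)$ vanishes outside a surface. This contradicts (b).
\end{proof}

\subsection{The residue field}

\begin{defn}
Let $\sB$ be a graded module whose weights form an interval. It is \emph{balanced} if, for every submodule $\sN$, the ratio $\dim\sN_j/\dim\sB_j$ is a non-increasing function of $j$ on this interval.
\end{defn}

Direct sums of copies of a balanced module are balanced. To check the condition one can use symmetry. The function
\begin{equation}\label{eq:super}
T\mapsto\frac{\dim T}{\dim\sB_{j+1}}-\frac{\dim(V^\vee T)}{\dim\sB_j}
\end{equation}
on subspaces $T\subset\sB_{j+1}$ is supermodular. So there is a unique largest subspace on which it is maximal, and this subspace is invariant under all symmetries. It is therefore enough to check that \eqref{eq:super} is $\leq0$ on invariant subspaces. In particular \emph{exterior algebras are balanced}, since each $\Lambda^j\C^k$ is irreducible under $\mathrm{GL}_k$.

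\begin{prop}\label{prop:K}
The object $K_j$ is $\sigma$-semistable of phase $j/3$.
\end{prop}
\begin{proof}
Let $y$ be a point of a general line $\ell$. We first show that $Q=R_y\langle j-2\rangle$ is semistable. It is an extension of $L_{j+1}(\ell)$ by $L_j(\ell)$, so its phases lie in $[\frac j3,\frac{j+1}3]$. Suppose that $Q$ is not semistable, and let $A$ be its first Harder--Narasimhan factor. Then $Z(A)$ lies in the triangle with vertices $0$, $9\zeta^{j+1}$, $Z(Q)$, and not on the side joining $0$ and $Z(Q)$. After division by $3\eta\zeta^j$ the vertices are $0$, $1+\zeta$, $3$. The only non-real point of $\Z[\zeta]$ in this triangle is $1+\zeta$. By \eqref{eq:Z} we get $Z(A)=9\zeta^{j+1}$. Then $A\to L_{j+1}(\ell)$ is an isomorphism and $Q$ is decomposable. But $\sB(Q)$ is indecomposable.

By \eqref{eq:triangles}, the phases of each $K_j$ now lie in $[\frac j3-\frac16,\frac j3+\frac16]$. We treat $K_0$; the other cases differ by a translation of the indices. Take the triangle $A\to K_0\to B$ with $A\in\PP(0,\frac16]$ and $B\in\PP[-\frac16,0]$. Let $\sK$ and $\sN$ be the kernel and the image of $\sB(A)\to\sB(K_0)$. By \eqref{eq:betti}, $\sK_j$ is a quotient of $\Hom(K_j,B)$, which vanishes for $j\geq1$. It is also a subspace of $\Hom(A,K_{j+3})^\vee$, which vanishes for $j\leq-4$. Hence $\theta_0(\sK)\leq0$. The module $\sB(K_0)$ is $\Lambda V$, placed in weights $-3,\dots,3$. As it is balanced, $\dim\sN_j\leq\dim\sN_{-j}$ for $j\geq0$, and so $\theta_0(\sN)\leq0$. Therefore $\Im Z(A)\leq0$, and $A=0$. Since $Z(K_0)$ is real, $K_0=B$ lies in $\PP(0)$.
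\end{proof}

\subsection{From Betti modules to objects}

\begin{defn}
A graded module $\sB$ is \emph{semistable of phase $\phi$} if its weights lie in $(3\phi-3,3\phi+3)$, if $Z(\sB)\in\R_{>0}e^{i\pi\phi}$, and if $\theta_\phi(\sN)\leq0$ for every submodule $\sN$. It is \emph{stable} if moreover equality holds only for $\sN=0$ and $\sN=\sB$.
\end{defn}

Translating the weights and dualizing preserve (semi)stability, with the obvious change of phase.

\begin{thm}\label{thm:criterion}
Let $E\in\Ku(Y)$. If $\sB(E)$ is semistable (resp.\ stable) of phase $\phi$, then $E$ is $\sigma$-semistable (resp.\ $\sigma$-stable) of phase $\phi$.
\end{thm}
\begin{proof}
By \eqref{eq:betti} and Proposition \ref{prop:K}, the Betti module of an object of $\PP[a,b]$ has weights in $[3a-3,3b+3]$.

We first bound the phases of $E$. Let $A\to E\to B$ be the triangle in which $A$ is the first Harder--Narasimhan factor, of phase $\phi^+$. The module $\sB(A)$ has a weight $j\geq3\phi^+$, because weights in $[3\phi^+-3,3\phi^+)$ alone cannot give $Z(A)\in\R_{>0}e^{i\pi\phi^+}$. For this $j$ we have $\Hom(K_j,B)=0$, so $\sB_j(A)$ injects into $\sB_j(E)$. Hence $3\phi^+$ is at most the largest weight of $\sB(E)$. Dually, three times the smallest phase of $E$ is at least the smallest weight. It follows that $E\in\PP(\phi-1,\phi+1)$.

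Now consider any triangle $A\to E\to B$ with $A\in\PP(\geq\phi)$ and $B\in\PP(\leq\phi)$. Let $\sK$ and $\sN$ be the kernel and the image of $\sB(A)\to\sB(E)$. As $\sK$ is a submodule of $\sB(A)$ and a quotient of $\sB(B[-1])$, its weights lie in $[3\phi-3,3\phi]$. So both terms on the right of
\begin{equation}\label{eq:two}
\Im\big(e^{-i\pi\phi}Z(A)\big)=\theta_\phi(\sK)+\theta_\phi(\sN)
\end{equation}
are $\leq0$. Taking for $A$ the part of $E$ with phases in $(\phi,\phi+1)$, we find $A=0$. Thus $E\in\PP(\phi-1,\phi]$, and the value of $Z(E)$ shows that $E\in\PP(\phi)$.

Finally, assume that $\sB(E)$ is stable and that $A,B\in\PP(\phi)$. Then both terms in \eqref{eq:two} vanish. So the weights of $\sK$ lie in $\{3\phi-3,3\phi\}$, and $\sN$ is $0$ or $\sB(E)$. In the first case $\sB(A)=\sK$, and in the second $\sB(B[-1])=\sK$. By \eqref{eq:mod3}, one of $A$ and $B$ is zero.
\end{proof}

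\section{Ulrich sheaves and stability conditions}\label{sec:ulrich}

Here we prove Theorem \ref{thm:ulrich}. Let $U$ be an Ulrich sheaf of dimension $m$ and put $U_0=H^0(U)$. Choose a decomposition $V=V'\oplus V''$ such that $V'$ defines a finite projection of the support to $\P^m$, and put $S'=\Sym V'$. Then $\RG_{\geq0}(U)=S'\otimes U_0$ as an $S'$-module. The sheaf $U$ is semistable, and its subsheaves and quotients with the same reduced Hilbert polynomial are Ulrich, as one sees on the trivial bundle on $\P^m$.

\begin{lem}\label{lem:ulrich}
For $k\geq0$ the module $\sB=\sB(U(k))$ is balanced. If $U$ is stable, the only submodules $\sN$ for which $\dim\sN_j/\dim\sB_j$ is constant are $0$ and $\sB$.
\end{lem}
\begin{proof}
Multiply the action of $V''$ on $S'\otimes U_0$ by $t\in\C$. This gives a flat family of Ulrich sheaves on $\P^5$. For $t\neq0$ they are projectively equivalent to $U$, and for $t=0$ we get $\OO_{\P^m}\otimes U_0$. Having a submodule with given graded dimensions is a closed condition. So for the first claim we may assume that $U=\OO_{\P^m}$.

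In this case
\[\sB=\bigoplus_{a,b}H^0(\P^m,\Omega^a(a+k))\otimes\Lambda^bV''.\]
The nonzero summands are irreducible and pairwise non-isomorphic under $\mathrm{GL}(V')\times\mathrm{GL}(V'')$. The action of $V^\vee$ maps the summand $(a,b)$ onto the sum of the summands $(a-1,b)$ and $(a,b-1)$. For $k=0$ we have an exterior algebra. For $k\geq1$ the summand $(a,b)$ has dimension $e_ag_b$, where
\[e_a=\binom{k+a-1}{a}\binom{k+m}{m-a},\qquad g_b=\binom{5-m}{b}\]
are log-concave sequences. We conclude as in Harper's product theorem \cite{Harper}. Fix $j$, and let $\mu$ and $\nu$ be the probability measures on the set of indices $a$ which are proportional to $e_ag_{j+1-a}$ and $e_ag_{j-a}$. Log-concavity of $g$ says that $\mu(a)/\nu(a)$ is non-decreasing, so $\mu(a\leq a_1)\leq\nu(a\leq a_1)$. Log-concavity of $e$ says that $\mu(a)/\nu(a-1)$ is non-increasing, so $\mu(a\geq a_0)\leq\nu(a\geq a_0-1)$. Adding, we find $\mu([a_0,a_1])\leq\nu([a_0-1,a_1])$. An invariant subspace of $\sB_{j+1}$ corresponds to a set of indices. Summing over its maximal intervals, we see that \eqref{eq:super} is $\leq0$.

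Now let $U$ be stable, and let $\sN$ have constant ratio $t$. We have $\sB_1=\ker(V\otimes\sB_0\twoheadrightarrow H^0(U(k+1)))$ and $\sN_1\subset V\otimes\sN_0$. Hence
\[\dim V\sN_0\leq6\dim\sN_0-\dim\sN_1=t\,h^0(U(k+1)).\]
The Kronecker module $V'\otimes S'_k\to S'_{k+1}$ is stable. Indeed it is polystable, because its Harder--Narasimhan filtration and its socle are $\mathrm{GL}(V')$-invariant; and its endomorphisms are those of $\OO_{\P^m}(k)$, which are scalars. The pair $(\sN_0,V\sN_0)$ is a Kronecker submodule of $(S'_k,S'_{k+1})\otimes U_0$ of at least the same slope. So it equals $(S'_k,S'_{k+1})\otimes U_0'$ for a subspace $U_0'\subset U_0$. Then $S'_k\,VU'_0\subset S'_{k+1}U_0'$, and by freeness $VU'_0\subset V'U'_0$. Thus $S'\otimes U_0'$ is an $R$-submodule, and it defines an Ulrich subsheaf of $U$. Therefore $t$ is $0$ or $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ulrich}]
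Put $k=n-1$, so that $\pr(U(n))=\Phi(U(k))[2]$.

Assume first that $k\geq0$, and let $\sB=\sB(U(k))$. If $k=0$, then $\dim\sB_j=\binom{5-m}{j}\dim U_0$, and $Z(\sB)$ has phase $\phi=(5-m)/6$. If $k\geq1$, then $Z(\sB)=\sum\eta^{5-i}h_i$ by \eqref{eq:ZG}, with $h_0\geq h_1\geq\dots\geq h_4\geq0$ and $h_0>0$. Hence
\[\Im(\zeta^{-2}Z(\sB))=\tfrac{\sqrt3}2(9h_0-3h_2-3h_3-2h_4)>0,\]
and $Z(\sB)$ has phase $\phi\in(\frac23,\frac56]$. In both cases the weights lie in $(3\phi-3,3\phi+3)$.

Let $\sN$ be a submodule and $t_j=\dim\sN_j/\dim\sB_j$. By Lemma \ref{lem:ulrich} there is a number $t$ with $t_j\geq t$ for $j<3\phi$ and $t_j\leq t$ for $j>3\phi$. As $\theta_\phi(\sB)=0$,
\[\theta_\phi(\sN)=\sum_j(t_j-t)\sin\pi\big(\tfrac j3-\phi\big)\dim\sB_j\leq0,\]
with equality only if $t_j$ is constant. So $\sB$ is semistable, and it is stable if $U$ is. Theorem \ref{thm:criterion} applies. Full faithfulness is Lemma \ref{lem:ff}.

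If $-m\leq k<0$, then $\Phi(U(k))=\Phi(U)\langle2k\rangle$, because $U(-1),\dots,U(-m)$ have no cohomology. The Betti module is a translate of $\sB(U)$, and we conclude in the same way.

Finally, let $k<-m$. The complexes of the form $\RG_{\geq0}(G)$ are exactly those which live in internal degrees $\geq0$ and whose local cohomology at the vertex lives in degrees $<0$. Since $\omega_R=R(-3)$, local duality shows that $\RHom_R(-,R(-2))$ exchanges these two conditions. It therefore sends $\RG_{\geq0}(U(k))$ to $\RG_{\geq0}(U'(-m-k))[m-4]$, where $U'=\mathcal Ext^{4-m}(U,\omega_Y)(m+1)$. The functor $U\mapsto U'$ is a duality of the category of Ulrich sheaves of dimension $m$. On matrix factorizations, dualizing over $R$ is transposition, up to a translation of the weights. So the Betti module of $\Phi(U(k))$ is a translate of the dual of $\sB(U'(-m-k))$, and again we conclude by the first case.

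If $U$ is not stable, it is an extension of two nonzero Ulrich sheaves. Their projections are semistable of the same phase, so $\pr(U(n))$ is not stable.
\end{proof}

\section{Stability for large twists of semistable sheaves}\label{sec:large}

This section contains the proof of Theorem \ref{thm:main}. We first show that a destabilizing submodule gives a space of sections with small restrictions to linear subspaces. Then we prove that such a space consists of all the sections of a subsheaf. The moduli spaces are treated at the end.

Sheaves of dimension zero are Ulrich. So we fix a Hilbert polynomial $p$ of degree $m$, with $1\leq m\leq4$, and multiplicity $r$. We let $G$ range over the bounded family of semistable sheaves on $\P^5$ with Hilbert polynomial $p$. The integer $n$ is large, and in particular $G(n)$ is regular. All implicit constants, and the lower bound for $n$, depend only on $p$.

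\subsection{Reduction to spaces of sections}

Write $\Delta q(n)=q(n)-q(n-1)$ for a polynomial $q$. By \eqref{eq:ZG}, the module $\sB=\sB(G(n+1))$ has $Z(\sB)=\sum\eta^{5-i}\Delta^ip(n)$. The phase $\phi$ of this number tends to $\frac56$ as $n$ grows. For $0\leq l\leq k\leq5$ set
\[\Theta_{k,l}=\sum_{j=0}^l\binom kj\sin\pi\big(\tfrac j3-\phi\big).\]
For $\phi=\frac56$ the six sines are $\frac12(-1,-2,-1,1,2,1)$, and $\Theta_{k,l}\leq-\frac12$ unless $k=l=5$. So for large $n$
\begin{equation}\label{eq:Theta}
\Theta_{k,l}\leq-\tfrac13\qquad\text{for }(k,l)\neq(5,5).
\end{equation}
Put $c_0=\Theta_{5,5}$, and $c_i=-\Theta_{5-i,5-i}$ for $1\leq i\leq4$. For a polynomial $q$ of degree at most $4$ define
\[\vartheta(q)=c_0q(n)-\sum_{i\geq1}c_i\Delta^iq(n)=\Im\Big(e^{-i\pi\phi}\sum_i\eta^{5-i}\Delta^iq(n)\Big).\]
From $\vartheta(p)=0$ we get $c_0/c_1=m/n+O(n^{-2})$. If $q$ is a fixed polynomial of degree $e<m$ with leading coefficient $b$, it follows that
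\begin{equation}\label{eq:sign}
\vartheta(q)\sim c_1\,b\,(m-e)\,n^{e-1}\qquad\text{as }n\to\infty.
\end{equation}
Let $W$ be a space of sections of a sheaf. We denote by $w_i(W)$ the dimension of its restriction to a general linear subspace of codimension $i$, and we put
\[\vartheta(W)=c_0\dim W-\sum_{i\geq1}c_iw_i(W),\qquad\rho(W)=\frac{m!}{n^m}\dim W.\]

\begin{lem}\label{lem:reduction}
Let $\sN\subset\sB$ be a submodule with top part $W\subset H^0(G(n))$. Then $\delta=\dim\sN_0-\sum_{i\geq0}w_i(W)$ is non-negative, and
\[\theta_\phi(\sN)\leq\vartheta(W)-\tfrac13\delta.\]
Moreover, $\sN=0$ if $\sN_0=0$, and $\sN=\sB$ if $W=H^0(G(n))$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:flag} to $G(n)$, with a flag which is general also for $W$. It induces a filtration of $\sN$ whose $i$-th factor is a submodule of $\Lambda V_{i+1}\otimes H^0(G(n)|_{\Pi_i})$. Put $k=5-i$, and write $\binom kju_j$ for the graded dimensions of this factor. As exterior algebras are balanced,
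\[u_0\geq u_1\geq\dots\geq u_k\geq w_i(W),\]
and the last inequality is an equality for $i=0$. By summation by parts and \eqref{eq:Theta}, the value of $\theta_\phi$ on the factor is
\[\Theta_{k,k}u_k+\sum_{l<k}\Theta_{k,l}(u_l-u_{l+1})\leq\Theta_{k,k}w_i(W)-\tfrac13\big(u_0-w_i(W)\big).\]
Summing over $i$ gives the inequality. The remaining claims follow from the chain of inequalities for the $u_j$.
\end{proof}

Suppose that $\theta_\phi(\sN)\geq0$. Then $\delta\leq3c_0\dim W=O(n^{m-1})$. Also $w_i(W)=O(n^{m-1})$ for $i\geq1$, and $VW\subset\sN_0$. So there is a constant $C_0$, depending only on $p$, such that
\begin{equation}\label{eq:hyp}
\vartheta(W)\geq0\qquad\text{and}\qquad\rho(VW)\leq\rho(W)+C_0/n.
\end{equation}

\subsection{Restriction to a general hyperplane}

The next lemma is a version for vectors of polynomials of an argument of Green (see \cite{Green}). We write $(W:x^j)$ for the space of all $s$ with $x^js\in W$.

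\begin{lem}\label{lem:gin}
Let $S'$ be a polynomial ring in at least two variables, and let $W\subset(S'_d)^{\oplus r}$ be a subspace. For general coordinates $x_0,x_1,\dots$ there are homogeneous ideals $I^1,\dots,I^r$ of $\bar S=S'/(x_1)$, with Hilbert functions independent of the coordinates, such that
\[\dim W=\sum_{k}\sum_{e\leq d}\dim I^k_e,\qquad w_1(W)=\sum_k\dim I_d^k.\]
For $j\leq d$, the values of $(W:x_1^j)$ at the point $[1:0:\dots:0]$ span a space of dimension at most the number of $k$ with $I^k_{d-j}\neq0$.
\end{lem}
\begin{proof}
Let $T_e\subset\bar S_e^{\oplus r}$ be the image of $(W:x_1^{d-e})$. Then $\dim W=\sum_{e\leq d}\dim T_e$ and $w_1(W)=\dim T_d$. The spaces $(W:x^{j+1})$ form a vector bundle near the general linear form $x_1$. So, given $s\in(W:x_1^{j+1})$ and a linear form $y$, we can deform $s$ to $s_t$ with $(x_1+ty)^{j+1}s_t\in W$. Differentiating at $t=0$ gives $(j+1)ys+x_1\dot s\in(W:x_1^j)$. Hence $\bar S_1T_e\subset T_{e+1}$ for $e<d$.

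Order the monomials of $\bar S$ lexicographically, with $x_0$ largest. For a monomial $\mu$ of degree $e\leq d$, let $T_\mu\subset\C^r$ be the space of coefficients of $\mu$ in the elements of $T_e$ which involve no larger monomial. Then $\dim T_e=\sum_\mu\dim T_\mu$, and $T_\mu\subset T_{x_i\mu}$ if $e<d$. Let $I^k$ be generated by the $\mu$ with $\dim T_\mu\geq k$. The two formulas follow. The last claim holds because $T_{x_0^{d-j}}$ is the space of values in question.
\end{proof}

Suppose that $S'$ has $m+1$ variables, and put $f_k=\dim I_d^k$. We claim that there are integers $0\leq q_k\leq d+1$ such that $I^k_{d-j}=0$ for $j\geq q_k$, and such that for $q_k>0$
\begin{equation}\label{eq:q}
f_k\geq\frac{q_k^{m-1}}{(m-1)!},\qquad\sum_{e\leq d}\dim I^k_e\leq\binom{q_k+m}{m}\leq\frac{q_k+m^2+m}{m}\,f_k.
\end{equation}
For $m=1$ take $q_k=\sum_{e\leq d}\dim I_e^k$. For $m\geq2$ let $q_k$ be the least $q\geq0$ with $f_k<\binom{q+m-1}{m-1}$. By Macaulay's theorem, lexicographic segments have the smallest growth. So $\dim I^k_e\geq\binom{s+m-1}{m-1}$ with $s\geq0$ implies $\dim I^k_{e+1}\geq\binom{s+m}{m-1}$. Hence $\dim I^k_{d-j}<\binom{q_k-j+m-1}{m-1}$ for $j\leq q_k$. Together with $f_k\geq\binom{q_k+m-2}{m-1}$, this gives the claim.

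\begin{lem}\label{lem:codim}
Let $\tau>0$ be real. If $W\subset(S'_d)^{\oplus r}$ has codimension $\kappa<\binom{d+\tau}{d}$, then its restriction to a general hyperplane has codimension at most $\tau\kappa/d$. Here $r$ and the number of variables are arbitrary.
\end{lem}
\begin{proof}
Let $h_k$ be the Hilbert function of $\bar S/I^k$. The two codimensions are $\sum_k\sum_{e\leq d}h_k(e)$ and $\sum_kh_k(d)$. We use the following form of Macaulay's theorem \cite{BFS}: if $h_k(e)=\binom{e+t}{e}$ with $t\geq0$ real, then $h_k(e-1)\geq\binom{e-1+t}{e-1}$. If $h_k(d)\neq0$, write $h_k(d)=\binom{d+t}{d}$. Then
\[\sum_{e\leq d}h_k(e)\geq\binom{d+t+1}{d}=\frac{d+t+1}{t+1}\,h_k(d).\]
The hypothesis forces $t+1<\tau$, and the lemma follows by summing over $k$.
\end{proof}

\subsection{From spaces of sections to subsheaves}

\begin{prop}\label{prop:subsheaf}
Let $n$ be large and let $W\subset H^0(G(n))$ satisfy \eqref{eq:hyp}. Then $\vartheta(W)=0$, and $W=H^0(G'(n))$ for a subsheaf $G'\subset G$ whose Hilbert polynomial is a multiple of $p$.
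\end{prop}
\begin{proof}
Fix $\varepsilon>0$ with $(C_0+r)\varepsilon<\frac14$.

\emph{Step 1: consequences of $\vartheta\geq0$.} Let $F$ be any pure sheaf of dimension $m$ and multiplicity at most $r$, and let $T\subset H^0(F(n))$ satisfy $\vartheta(T)\geq0$. Take a general linear projection $\pi$ to $\P^m$. The sheaf $\pi_*F$ is torsion free, so it embeds in $\OO(a)^{\oplus r}$ for some $a$. This realizes $T$ as a subspace of $(S'_d)^{\oplus r}$, with $d=n+a$, and does not change $w_1(T)$. We use the numbers $f_k,q_k$ of $T$. From $c_0\dim T\geq c_1w_1(T)$ and \eqref{eq:q} we get
\begin{equation}\label{eq:squeeze}
\big(n-O(1)\big)\sum_kf_k\leq m\dim T\leq\sum_k\big(q_k+O(1)\big)f_k.
\end{equation}
These constants do not depend on $F$ or $a$. If $T\neq0$, then some $q_k$ is at least $n-O(1)$. By \eqref{eq:q} and the left inequality,
\begin{equation}\label{eq:gap}
\rho(T)\geq1-O(1/n)\qquad\text{if }T\neq0.
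\end{equation}

Now let $F=G$. The sheaves $\pi_*G$ have a fixed Hilbert polynomial and bounded regularity, so we can take $a=O(1)$. Then $q_k\leq n+O(1)$ and $f_k=O(n^{m-1})$, and \eqref{eq:squeeze} gives $(n-q_k)f_k=O(n^{m-1})$ for each $k$. Thus $q_k>\varepsilon n$ implies $q_k\geq n-O(1)$. Let $s(T)$ be the number of such indices $k$. By \eqref{eq:q} and \eqref{eq:squeeze},
\begin{equation}\label{eq:integer}
s(T)-O(1/n)\leq\rho(T)\leq s(T)+r\varepsilon+O(1/n).
\end{equation}

\emph{Step 2: a subsheaf on $\P^m$.} Apply Step 1 to $W$. Put $s=s(W)$, $\GG=\pi_*G$ and $j=\lfloor\varepsilon n\rfloor$. Choose a general pencil $\langle x,x'\rangle$ of linear forms on $\P^m$. Inside $(S')^{\oplus r}$ define $W_0=W$ and $W_{i+1}=(W_i:x)\cap(W_i:x')$. Let $g_i=\dim(xW_i+x'W_i)-\dim W_i$. Since $xW_i\cap x'W_i=xx'W_{i+1}$, we have $\dim W_{i+1}=\dim W_i-g_i$. Since $xW_{i+1}+x'W_{i+1}\subset W_i$, we have $g_{i+1}\leq g_i$. So $\dim W_j\geq\dim W-jg_0$, and by \eqref{e:hypalias}
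\[\rho(W_j)\geq\rho(W)-C_0\varepsilon.\]
The space $W_j$ is contained in $(W:z^j)$ for every member $z$ of the pencil. A general point of $\P^m$, together with the member through it, is a general incident pair. By the last claim of Lemma \ref{lem:gin}, the values of $W_j$ at this point span a space of dimension at most $s$. Hence $x^jW_j\subset W$ generates a subsheaf of $\GG(n)$ of rank at most $s$. Let $\GG'(n)$ be its saturation, and let $W'=W\cap H^0(\GG'(n))$. Then
\begin{equation}\label{eq:most}
\rho(W')\geq\rho(W)-C_0\varepsilon>\rho(W)-\tfrac14.
\end{equation}

We will use the following remark twice. A subsheaf of $\OO(a)^{\oplus r}$ of rank $s'$ has a filtration whose factors are $s'$ nonzero subsheaves of $\OO(a)$. If their first Chern classes are $a-e_1,\dots,a-e_{s'}$, then $e_i\geq0$, and the $n$-th twist of the subsheaf has at most
\begin{equation}\label{eq:h0}
\sum_{i=1}^{s'}h^0(\P^m,\OO(n+a-e_i))
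\end{equation}
independent sections.

\emph{Step 3: $\GG'$ comes from a subsheaf of $G$.} Multiplication by $y\in V$ induces a map $\GG'\to(\GG/\GG')(1)$, and we must show that it vanishes. If it does not, its kernel has rank at most $s-1$, because the target is torsion free. By \eqref{eq:integer}, \eqref{eq:most} and \eqref{eq:h0}, the image of $W'$ under this map has $\rho\geq\frac34-O(1/n)$. On the other hand $xW'\subset H^0(\GG'(n+1))$. Therefore
\[\rho(VW)\geq\rho(W')+\tfrac34-O(1/n)\geq\rho(W)+\tfrac12-O(1/n),\]
contradicting \eqref{eq:hyp}. So $\GG'=\pi_*G'$ for a saturated subsheaf $G'\subset G$.

\emph{Step 4: $G'$ is bounded.} Let $W''$ be the image of $W$ in $H^0((G/G')(n))$. The sequence $0\to G'\to G\to G/G'\to0$ stays exact on a general linear subspace. Hence $w_i(W)\geq w_i(W')+w_i(W'')$, and
\[\vartheta(W)\leq\vartheta(W')+\vartheta(W'').\]
We have $\rho(W'')<\frac14$ by \eqref{eq:most}. Applying \eqref{eq:gap} to the pure sheaf $G/G'$, we see that $\vartheta(W'')<0$ unless $W''=0$. Thus
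\begin{equation}\label{eq:first}
0\leq\vartheta(W)\leq\vartheta(W'),\quad\text{with equality on the right only if }W=W'.
\end{equation}
In particular \eqref{eq:integer} holds for $W'$. By \eqref{eq:most} and the choice of $\varepsilon$, the integer $s(W')$ is at least $s$. This improves \eqref{eq:most} to $\rho(W')\geq s-O(1/n)$. Comparing with \eqref{eq:h0}, we find that $\GG'$ has rank $s$, that its numbers $e_i$ are $O(1)$, and that $W'$ has codimension $\kappa=O(n^{m-1})$ in $H^0(G'(n))$.

So $G'$ is zero or a saturated subsheaf whose slope is bounded below independently of $n$. By Grothendieck's lemma \cite[Lemma 1.7.9]{HL}, such subsheaves form a bounded family. In particular they have finitely many Hilbert polynomials $p'$, and they are $b$-regular for a fixed $b$.

\emph{Step 5: conclusion.} Put $d'=n-b$. The preimage of $W'$ under the surjection $H^0(G'(b))\otimes S_{d'}\to H^0(G'(n))$ has codimension $\kappa$. For $\tau=m-\frac12$ and $n$ large we have $\kappa<\binom{d'+\tau}{d'}$, since the right side has order $n^\tau$. We apply Lemma \ref{lem:codim} repeatedly. By regularity, sections of $G'(n)|_{\Pi_i}$ lift to $\P^5$. So $W'|_{\Pi_i}$ has codimension at most $(\tau/d')^i\kappa$ in $H^0(G'(n)|_{\Pi_i})$, a space of dimension $\Delta^ip'(n)$. Therefore
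\[\vartheta(p')-\vartheta(W')\geq\kappa\Big(c_0-\sum_{i\geq1}c_i(\tau/d')^i\Big)=c_1\kappa\Big(\frac1{2n}-O(n^{-2})\Big).\]
Thus $\vartheta(W')\leq\vartheta(p')$, with equality only if $\kappa=0$.

Finally, $q=p'-\frac srp$ has degree less than $m$. By the semistability of $G$, it is zero or has negative leading coefficient. There are finitely many such $q$. So for large $n$, \eqref{eq:sign} gives $\vartheta(p')=\vartheta(q)\leq0$, with equality only if $q=0$. In view of \eqref{eq:first}, all our inequalities are equalities. Hence $\vartheta(W)=0$, $W=H^0(G'(n))$ and $q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
For large $n$ the weights of $\sB=\sB(G(n+1))$ lie in $(3\phi-3,3\phi+3)$. Let $\sN$ be a submodule with $\theta_\phi(\sN)\geq0$, and let $W$ be its top part. By Lemma \ref{lem:reduction} and Proposition \ref{prop:subsheaf}, we have $\theta_\phi(\sN)=\delta=0$. So $\sB$ is semistable. If $G$ is stable, then $W$ is $0$ or $H^0(G(n))$. In the first case $\delta=0$ gives $\sN_0=0$, hence $\sN=0$. In the second case $\sN=\sB$. So $\sB$ is stable.

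None of this involves $Y$. If $G$ is a sheaf on $Y$, Theorem \ref{thm:criterion} shows that $\Phi(G(n+1))=\pr(G(n+2))[-2]$ is $\sigma$-semistable, resp.\ $\sigma$-stable, of phase $\phi$.
\end{proof}

\subsection{The moduli spaces}

We now allow $m=0$ again. We take $n$ so large that the following holds for every semistable sheaf $G$ with Hilbert polynomial $\frac srp$, $1\leq s\leq r$: the sheaf $G(n)$ is regular, and $\Phi(G(n))$ is $\sigma$-semistable, and $\sigma$-stable if $G$ is stable. All these objects have the same phase.

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
The projection functor is compatible with base change \cite{Kuz11}. So $G\mapsto\Phi(G(n))$ defines a morphism between the stacks of semistable objects, and by (S2) a proper morphism $\overline M_H(u)\to\overline M_\sigma(v)$. It sends polystable sheaves to polystable objects. By Lemma \ref{lem:ff} it is injective on closed points.

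Let $G$ be polystable. By the same lemma, the morphism of stacks is an isomorphism on automorphism groups at $G$, and is injective on tangent spaces. So it induces closed immersions between the infinitesimal neighbourhoods of the two residual gerbes. The automorphism groups are reductive, so these immersions are surjective on global functions. The completed local rings of the good moduli spaces are the inverse limits of these finite-dimensional rings of functions (see \cite{AHR}). Hence the map on completed local rings is surjective. A proper, injective and unramified morphism is a closed immersion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
By \eqref{eq:betti}, the numbers $b_j$ are, up to renumbering, the ranks of the linear resolution of $G(n)$. These are determined by the Hilbert polynomial. Let $X\subset M_\sigma(v)$ be the locally closed subset of objects whose Betti modules have the same graded dimensions, with its reduced structure. Strictly semistable sheaves go to strictly semistable objects. So by (2) the image of $M_H(u)$ is closed in $X$, and it remains to show that it is open.

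Take a universal family \'etale locally on $X$. The spaces $\sB_j(E)=\Hom(K_{j-3},E)$ have constant dimension, so they form vector bundles. By the Yoneda lemma, the action of $V^\vee$ is induced by fixed morphisms between the $K_j$. So the linear complexes $(\sB(E)\otimes S,D_1)$ form an algebraic family. The condition of being a resolution is open, by the Buchsbaum--Eisenbud criterion \cite[Theorem 3.3]{Eis05}, and it holds on the image.

Where it holds, the resolved modules $\sM_E$ form a flat family. They are killed by $f$, as $D_1D_2+D_2D_1=f$, and $E\cong\sM_E$ by Section \ref{sec:mf}. The resolution is linear of length at most $5$, so the local cohomology of $\sM_E$ vanishes in degrees $\geq0$. Hence $\sM_E=\RG_{\geq0}(G_E(n))$ for a flat family of sheaves $G_E$ on $Y$, and $E\cong\Phi(G_E(n))$. Being stable of class $u$ is an open condition on $G_E$, and we are done.
\end{proof}

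\section{Applications}\label{sec:appl}

We return to twisted cubics, and then draw the consequences for Hilbert schemes and for Harder--Narasimhan filtrations.

\subsection{Twisted cubics and other curves}\label{sec:cubics}

Assume that $Y$ contains no plane. Let $C$ be a generalized twisted cubic, and let $\Sigma$ be the cubic surface cut out by its span. Then $\Sigma$ is integral. If $C$ is arithmetically Cohen--Macaulay, $\II_{C/\Sigma}(2)$ is the cokernel of a $3\times3$ matrix of linear forms on $\P^3$ \cite{LLSvS}. It is thus an Ulrich sheaf of rank one on $\Sigma$, hence stable. Otherwise $C$ has an embedded point $y$, and $F'_C$ is a shift of $\pr(\OO_y)$ by the computation in \cite[Section 5.4]{LPZ}. In both cases Theorem \ref{thm:ulrich} shows that $F'_C$ is $\sigma$-stable. The isomorphism $M_\sigma(2\lambda_1+\lambda_2)\cong M_Y$ follows from this as in \cite{LPZ}.

Theorem \ref{thm:ulrich} applies just as well to every integral curve in every smooth cubic fourfold. Let $\nu\colon\tilde C\to Y$ be its normalization, and let $L$ be a line bundle on $\tilde C$ without cohomology. Then $(\nu_*L)(1)$ is a stable Ulrich sheaf. So for each $n\in\Z$ the object $\pr((\nu_*L)(n))$ is $\sigma$-stable, and it determines the curve and $L$.

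\subsection{Hilbert schemes}

\begin{cor}\label{cor:hilb}
For every closed subscheme $C\subsetneq Y$, the object $\pr(\II_C(n))$ is $\sigma$-stable for all $n$ beyond a bound depending only on the Hilbert polynomial of $C$. For such $n$, every connected component of the Hilbert scheme of subschemes of codimension at least two with this polynomial is a closed subscheme of a moduli space $M_\sigma(v)$.
\end{cor}
\begin{proof}
Nonzero ideal sheaves are stable. In codimension at least two we have $\Hom(\II_C,\OO_Y)=\C$. So $\II_C$ determines $C$, and $\Hom(\II_C,\OO_C)$ injects into $\Ext^1(\II_C,\II_C)$. Hence $C\mapsto\II_C$ is a closed immersion into $M_H(u)$, and we apply Theorem \ref{thm:main}.
\end{proof}

For twisted cubics, the twist $n=2$ gives the map $M_3\to M_Y$, while large twists embed the tenfold $M_3$ itself.

\subsection{Gieseker stability as a limit}

We order semistable sheaves by their reduced Hilbert polynomials, declaring sheaves of smaller dimension to be larger. Every coherent sheaf then has a Harder--Narasimhan filtration.

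\begin{cor}\label{cor:HN}
Let $G$ be a nonzero coherent sheaf on $Y$. For $n\gg0$ the functor $\pr(-\otimes\OO_Y(n))$ sends the Harder--Narasimhan filtration of $G$ to that of $\pr(G(n))$. In particular, $G$ is (semi)stable if and only if $\pr(G(n))$ is $\sigma$-(semi)stable for all $n\gg0$.
\end{cor}
\begin{proof}
The factors $G_i$ of $G$ give $\sigma$-semistable objects $\Phi(G_i(n))$ with phases close to $\frac56$. Let $p_1$ and $p_2$ be the Hilbert polynomials of two consecutive factors. For a suitable $\lambda\geq0$, the polynomial $p_1-\lambda p_2$ has smaller degree than $p_2$ and positive leading coefficient. By \eqref{eq:sign}, applied with $p=p_2$, the first factor has the larger phase for large $n$. This proves the first claim. The second follows, since strictly semistable sheaves give strictly semistable objects.
\end{proof}

\begin{rmk}\label{rmk:twist}
In view of Theorem \ref{thm:ulrich} and Lemma \ref{lem:ff}, one might hope that $\Phi(G)$ is $\sigma$-semistable for every regular stable sheaf $G$. This fails on every $Y$. Let $C$ consist of $k\geq2$ points on a line $\ell\subset Y$. The stable sheaf $G=\II_C(k)$ is regular and surjects onto $\OO_\ell$. By Lemma \ref{lem:ff} there is a nonzero map from $\Phi(G)$ to $F_\ell$, which has phase $\frac23$. On the other hand, the phases of $\Phi(G)$ lie in $[0,\frac53]$ by the proof of Theorem \ref{thm:criterion}, and the phase of $Z(\Phi(G))=Z(\Phi(\OO_Y(k)))-k\eta^5$ tends to $\frac56$. So $\Phi(G)$ is unstable for large $k$. In particular, $n_0$ in Theorem \ref{thm:main} cannot be chosen independently of $p$.
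\end{rmk}

\makeatletter
\immediate\write\@auxout{\string\newlabel{e:hypalias}{{5.3}{}{}{equation.5.3}{}}}
\makeatother

\end{document}
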